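\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\f}[1]{\mathfrak{#1}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hq}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Herm}{Herm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{quest}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Classification of geodesic orbit manifolds]{On the classification of geodesic orbit Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all simply connected Riemannian manifolds whose geodesics are orbits of one-parameter groups of isometries. First we find all geodesic orbit metrics on homogeneous spaces of reductive groups, by a reduction to the recently settled case of compact simple groups. Then we classify geodesic orbit nilmanifolds: they are obtained from naturally reductive ones by attaching blocks of six types. Finally we show that a single construction combines these two ingredients into every simply connected geodesic orbit manifold, up to direct factors $(Spin(7)\ltimes\R^7)/G_2$.

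\vspace{2mm}\noindent 2020 Mathematics Subject Classification: 53C30, 53C22, 22E25.

\vspace{2mm}\noindent Key words and phrases: geodesic orbit manifolds, nilmanifolds, little Weyl group, factorizations of Lie algebras.
\end{abstract}

\maketitle

\section{Introduction, notation and useful facts}

Throughout, manifolds are connected, and \emph{generic} means lying in a suitable open dense set.

\begin{definition}
A Riemannian homogeneous space $G/H$, with $G$ connected and $H$ compact, is a \emph{geodesic orbit space} (GO-space) if each geodesic is an orbit of a one-parameter subgroup of $G$. A \emph{GO-manifold} is a GO-space of its own connected isometry group.
\end{definition}

For a module $V$ over a Lie algebra $\f a$, we write $\f a_x$ for the isotropy algebra of $x\in V$ and $V^{\f a}$ for the space of fixed vectors. The cotangent space of $G/H$ at $o=eH$ is the annihilator $\f h^0\subset\f g^*$ of $\f h$. We encode an invariant metric by the dual quadratic form $q$ on $\f h^0$, its \emph{cometric}.

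\begin{definition}
A polynomial $f$ on $\f h^0$ is \emph{central} for $(\f g,\f h)$ if, for every $\xi\in\f h^0$, the differential $df(\xi)\in\f g/\f h$ has a representative in $\f g_\xi$.
\end{definition}

Central polynomials are $\f h$-invariant. They form an algebra containing the restrictions of the invariant polynomials on $\f g^*$. If $\f h$ is enlarged, their restrictions remain central. Since $\frac12dq(\xi)$ is the vector dual to $\xi$, the geodesic lemma takes the following form; compare \cite{To}.

\begin{lemma}[\cite{KV}]\label{geo}
$G/H$ is a GO-space if and only if its cometric is central.
\end{lemma}

Kowalski and Vanhecke \cite{KV} classified GO-spaces of dimension at most six. In general, only necessary conditions on the isometry algebra have been available. Gordon \cite{G96} proved that GO-nilmanifolds are at most two-step nilpotent. Nikonorov \cite{N17} studied the radical and the nilradical, showed that the latter is the kernel of the Killing form, and related the GO-property to principal isotropy algebras. Gordon and Nikonorov \cite{GN} described GO-manifolds diffeomorphic to $\R^n$ in terms of GO-nilmanifolds.

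GO-nilmanifolds have been determined within special classes, such as those of Heisenberg type \cite{Ri} and the non-singular ones \cite{NZ}; see also \cite{N24}. In the compact case there are classifications for positive Euler characteristic \cite{AN}, for abelian isotropy \cite{So}, and for simple isotropy \cite{CNN}. Recently H.~Chen, Z.~Chen, Z.~Yan and F.~Zhu \cite{CCYZ} treated all $G/H$ with $G$ compact and simple.

We remove these restrictions. Theorem \ref{red} lists the GO-metrics on $G/H$ for every reductive $G$. Theorem \ref{nil} classifies all simply connected GO-nilmanifolds. The main result, Theorem \ref{main}, describes all simply connected GO-manifolds. The preprint \cite{CCYZ} is used only in Theorem \ref{red} and its corollary.

Our approach to non-reductive groups is modelled on the work of Vinberg \cite{Vi} and Yakimova \cite{Ya} on commutative spaces, where a reductive part is separated from the nilradical and factorizations of Lie algebras are applied. Most blocks of Table \ref{t2}, and the space $(Spin(7)\ltimes\R^7)/G_2$, are known from that theory; see also \cite{Wo}.

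We need one elementary fact and two classical tables.

\begin{lemma}\label{tan}
For a proper Lie group action, the smooth vector fields tangent to all orbits form a Lie algebra. It suffices to check tangency on a dense set.
\end{lemma}

\begin{proof}
Invariant smooth functions separate the orbits. So a field is tangent to the orbits if and only if it annihilates these functions.
\end{proof}

Lift $df$ to a polynomial map $F:\f h^0\to\f g$. Centrality says that the field $\xi\mapsto F(\xi)\cdot\xi$ is tangent to the $H$-orbits. Hence, if $\Ad(H)$ is compact, centrality may be checked at generic points.

\begin{prop}[Onishchik \cite{On}]\label{oni}
Let a compact simple Lie algebra $\f s$ be the sum of proper subalgebras $\f a$ and $\f b$, which we then call factors. Up to automorphisms and interchange of the factors, one of the following holds:
\begin{enumerate}
\item $\f s=\f{su}(2n)$, $n\ge2$, $\f a=\f{sp}(n)$, and $\f b=\f{su}(2n-1)$ or $\f u(2n-1)$;
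\item $\f s=\f{so}(7)$, $\f a=\f g_2$, and $\f b=\f{so}(6)$, $\f{so}(5)$ or $\f{so}(5)\oplus\f{so}(2)$;
\item $\f s=\f{so}(2n)$, $n\ge4$, $\f a=\f{so}(2n-1)$, and $\f b$ is one of $\f{su}(n)$, $\f u(n)$, $\f{sp}(\frac n2)$, $\f{sp}(\frac n2)\oplus\f u(1)$, $\f{sp}(\frac n2)\oplus\f{sp}(1)$, $\f{spin}(7)$ $(n=4)$, $\f{spin}(9)$ $(n=8)$.
\end{enumerate}
In particular, every factor has a simple ideal of rank at least two.
\end{prop}

\begin{prop}[\cite{HH,El}]\label{pri}
Let $U$ be a non-trivial irreducible real module of a simple algebra $\f{su}(n)$ or $\f{so}(n)$. Suppose that its principal isotropy algebra has a simple ideal of rank at least two. Then, up to automorphisms, $U$ is a standard module or the spin module of $\f{so}(7)$, $\f{so}(9)$ or $\f{so}(10)$. For these spin modules the principal isotropy algebras are $\f g_2$, $\f{spin}(7)$ and $\f{su}(4)$. Moreover, the principal isotropy algebra of $\f{so}(9)$ on $\Lambda^3\R^9$ is zero.
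\end{prop}

Section 2 deals with reductive groups and Section 3 with nilmanifolds. In Section 4 we find how the nilradical can interact with a reductive part of the isometry algebra. Section 5 contains the classification, and Section 6 records what remains open.

\section{On geodesic orbit spaces of reductive groups}

For compact $\f g$ we identify $\f h^0$ with $\f h^\perp$ by an invariant inner product, and denote by $\xi_{\f a}$ the projection of $\xi$ to a subspace $\f a$. In Table \ref{t1} the embeddings are the standard ones, and $T$ spans the centre of the centralizer of $\f h'$ in $\f g$.

\begin{table}[ht]
\caption{Special forms}\label{t1}
\begin{tabular}{llll}
\hline
$\f g$&$\f h'$&range&forms on $\f h'^\perp$\\ \hline
$\f{su}(m+n)$&$\f{su}(n)$&$1\le m<n$&$(\xi,T)$\\
$\f{so}(4n+2)$&$\f{su}(2n+1)$&$n\ge2$&$(\xi,T)$\\
$\f e_6$&$\f{so}(10)$&&$(\xi,T)$\\
$\f{su}(2n+1)$&$\f{sp}(n)$&$n\ge2$&$(\xi,T)$ and $|\xi_{\f{su}(2n)}|^2$\\
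$\f{sp}(n+1)$&$\f{sp}(n)$&$n\ge1$&$|\xi_{\f{sp}(n)\oplus\f{sp}(1)}|^2$\\
$\f{so}(4n+1)$&$\f{su}(2n)$&$n\ge2$&$|\xi_{\f{so}(4n)}|^2$\\
$\f{so}(4n+3)$&$\f{su}(2n+1)$&$n\ge1$&$|\xi_{\f{so}(4n+2)}|^2-\frac1{2n+1}|\xi_{\R T}|^2$\\
$\f{so}(8+m)$&$\f{spin}(7)$&$1\le m\le3$&$|\xi_{\f{so}(8)}|^2$\\
$\f{so}(9)$&$\f g_2$&&$|\xi_{\f{so}(7)}|^2$\\
$\f{so}(8)$&$\f g_2$&&all $\f g_2$-invariant quadratic forms\\ \hline
\end{tabular}
\end{table}

Suppose that a simple ideal $\f h'$ of $\f h$ lies in a simple ideal $\f g_i$ of $\f g$, and that $(\f g_i,\f h')$ occurs in Table \ref{t1}, up to isomorphism. Evaluating a form from that row at $\xi_{\f g_i}$ gives a form on $\f h^\perp$. We call such forms \emph{special}.

\begin{prop}[{\cite[main theorem]{CCYZ}}; for simple $\f h$, \cite{CNN}]\label{simple}
Let $G$ be compact and simple, and let $H$ be closed. The central linear forms are spanned by the special ones. The central quadratic forms are spanned by $|\xi|^2$, the special quadratic forms, and the squares of special linear forms.
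\end{prop}

This restates the list of GO-cometrics in \cite{CCYZ}. Indeed, any central quadratic form becomes a cometric after adding a multiple of $|\xi|^2$. A linear form is central exactly when its square is, and the only forms of rank one in the resulting spaces are multiples of the forms $(\xi,T)^2$ above.

It follows that special forms are central for every compact $\f g$. The converse direction rests on Knop's little Weyl group. Related reductions of that group to simple factors are used in \cite{Lo2}.

\begin{prop}\label{factors}
Let $G$ be compact and semisimple, with simple ideals $\f g_i\subset\f g$, and let $H$ be closed. Call a form elementary if it equals $f_i(\xi_{\f g_i})$ with $f_i$ central for $(\f g_i,\f h\cap\f g_i)$. Then every central linear form is a sum of elementary ones. Every central quadratic form is a sum of elementary ones and of products of central linear forms.
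\end{prop}

\begin{proof}
We may assume that $H$ is connected and allow complex coefficients. Let $I_1,\dots,I_l$ be the restrictions to $\f h^\perp$ of basic invariants of $\f g$, and let $I$ be the algebra they generate.

A polynomial $f$ is central if and only if it is algebraic over $I$. Indeed, algebraicity means that generically $df$ is a combination of the $dI_k$, and this implies centrality. Conversely, at a generic $\xi$ the common kernel of the $dI_k$ is tangent to a level set, which lies in an adjoint orbit. So this kernel lies in $[\f g,\xi]\cap\f h^\perp$, where the differential of a central polynomial vanishes.

Knop's theorem (\cite[\S6]{Kn}; see also \cite{Lo1}) states the following. There are a subspace $\f a$ of a Cartan subalgebra $\f t=\bigoplus\f t_i$ and a finite reflection group $\Gamma$ on $\f a$, induced by elements of the Weyl group, such that the integral closure $R$ of $I$ in $\C[\f h^\perp]^H$ is isomorphic to $\C[\f a]^\Gamma$. The isomorphism preserves degrees and sends $F|_{\f h^\perp}$ to $F|_{\f a}$ for each invariant $F$ of $\f g$. The map $T^*(G_\C/H_\C)\to\operatorname{Spec}R$ is faithfully flat with irreducible general fibres. By this last property, every $H$-invariant polynomial algebraic over $I$ belongs to $R$. Thus $R$ is the algebra of central polynomials.

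As $\Gamma$ is a reflection group, $\f a=\f a^\Gamma\oplus V_1\oplus\dots\oplus V_m$ with non-trivial, absolutely irreducible, pairwise inequivalent modules $V_k$. The invariant quadratic forms are therefore spanned by products of invariant linear forms and by one form $q_k$ for each $V_k$.

The group $\Gamma$ acts on the image $\f a_i$ of the projection $\pi_i:\f a\to\f t_i$, and $\pi_i$ is equivariant. Some $\pi_i$ is injective on $V_k$. Since $V_k$ has multiplicity one in $\f a$, the form $q_k$ factors through this $\pi_i$. Since $\f a^\Gamma$ embeds in $\bigoplus\f a_i^\Gamma$, every invariant linear form is a sum of invariant forms that factor through the $\pi_i$.

Finally, let $f\in R$ correspond to $u\circ\pi_i$ with $u\in\C[\f a_i]^\Gamma$. Since $u$ is integral over the restricted invariants of $\f g_i$, so is $f$. Hence $f$ takes finitely many values on each fibre of the linear surjection $\f h^\perp\to\f g_i\cap(\f h\cap\f g_i)^\perp$, and so it is constant on the fibres. Thus $f=f_i(\xi_{\f g_i})$, and $f_i$ is central by the criterion above.
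\end{proof}

Now let $\f g$ be reductive and $H$ compact. Choose a Cartan decomposition of $[\f g,\f g]$ whose compact part contains the projection of $\f h$. Cartan duality, with the centre left unchanged, gives a compact real form $\f g_u\supset\f h$ of $\f g_\C$. By special forms of $(\f g,\f h)$ we mean those of $(\f g_u,\f h)$, extended to $\f h^0\otimes\C$.

\begin{theorem}\label{red}
Let $\f g$ be reductive. A Riemannian homogeneous space $G/H$ is a GO-space if and only if its cometric is a linear combination of
\begin{enumerate}
\item restrictions of $\f g$-invariant quadratic forms on $\f g^*$;
\item special quadratic forms;
\item products of two linear forms, each special or given by an element of the centre of $\f g$.
\end{enumerate}
For non-compact $\f g$, complex coefficients are allowed.
\end{theorem}

\begin{proof}
Generic centrality is a rank condition, so it depends only on the complexified pair. Hence we may assume that $\f g=\f c\oplus\f g'$ is compact with centre $\f c$, and that the projection $\bar{\f h}$ of $\f h$ to $\f g'$ generates a closed subgroup. We do not assume this of $\f h$ itself. All the listed forms are central, so only necessity needs proof.

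Dividing by $\f h\cap\f c$, we may regard $\f h$ as the graph of a homomorphism $\bar{\f h}\to\f c$. Then $\f h^\perp$ consists of the vectors $\lambda+e(a)+a$, where $\lambda\in\f g'\cap\bar{\f h}^\perp$, $a\in\f c$, and $e$ is a linear map from $\f c$ to the centre of $\bar{\f h}$. A form $q(\lambda,a)$ is central exactly when
\begin{equation}\label{mag}
\nabla_\lambda q\in\f g'_{\lambda+e(a)}+\bar{\f h}.
\end{equation}
In particular $q(\lambda,0)$ is central for $(\f g',\bar{\f h})$. The simple ideals of $\bar{\f h}$ and of $\f h$ are the same. So by Propositions \ref{simple} and \ref{factors} we may subtract listed forms and assume $q(\lambda,0)=0$.

Now $q=(Y_a,\lambda)+q(0,a)$, with $Y_a\in\f g'\cap\bar{\f h}^\perp$ linear in $a$. By invariance $[\bar{\f h},Y_a]=0$, so every element of $Y_a+\bar{\f h}$ commutes with $e(a)$. Thus \eqref{mag} gives $Y_a\in\f g'_\lambda+\bar{\f h}$, and $(Y_a,\lambda)$ is a central linear form for $(\f g',\bar{\f h})$. By the same two propositions it is a combination of special ones. Hence $q$ is a combination of the products (3).
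\end{proof}

\begin{corollary}
A GO-space of a reductive group that has no special forms is naturally reductive. In particular, every left-invariant geodesic orbit metric on a compact simple Lie group is naturally reductive.
\end{corollary}

\begin{proof}
Here $q$ is the restriction of an invariant form $c$. The vectors $dc(\xi)\in\f g_\xi$, $\xi\in\f h^0$, form an invariant complement to $\f h$, and each of them generates a geodesic. This is natural reductivity. For a compact simple group the isometry algebra is $\f g\oplus\f k$, with $\f k\subset\f g$ and isotropy algebra the diagonal $\f k$ \cite{OT}. No simple ideal of the latter lies in a simple ideal of $\f g\oplus\f k$.
\end{proof}

The second assertion was known for particular families; see \cite{CCW} and the survey in \cite{CCYZ}.

\section{On the structure of geodesic orbit nilmanifolds}

Let $\f v$ be a Euclidean space. A linear map $J:\f z^*\to\f{so}(\f v)$ defines a Lie algebra $\f n=\f v\oplus\f z$, with $\f z$ central, by $\zeta([X,X'])=(J_\zeta X,X')$.

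In Table \ref{t2}, $\f w_j$ and $\f e_j$ are subspaces of $\f{so}(\f v_j)$. Quaternions act on $\Hq^n$ from the right, and $\Herm_0$ is the space of traceless Hermitian matrices, acting from the left. The space $\Lambda^2\C^n$ consists of the maps $X\mapsto A\bar X$ with $A^t=-A$. In the last two rows, $\f w_j$ is the orthogonal complement of $\f k_j$ in $\f{so}(8)$ or $\f{so}(7)$, acting on the first tensor factor.

\begin{table}[ht]
\caption{Blocks}\label{t2}
\begin{tabular}{lllll}
\hline
&$\f k_j$&$\f v_j$&$\f w_j$&$\f e_j$\\ \hline
1&$\f{sp}(n)$, $n\ge1$&$\Hq^n$&$0$&$\Imm\Hq$\\
2&$\f{sp}(n)$, $n\ge2$&$\Hq^n$&$\Herm_0\otimes\, i$&$\Imm\Hq$\\
3&$\f{su}(2n)$, $n\ge2$&$\C^{2n}$&$\Lambda^2\C^{2n}$, or $\R^6\subset\Lambda^2\C^4$&$\R i$\\
4&$\f u(2n+1)$, $n\ge1$&$\C^{2n+1}$&$\Lambda^2\C^{2n+1}$&$\R i$\\
5&$\f{spin}(7)$&$\R^8\otimes\R^d$, $d\le3$&$\R^7$&$0$\\
6&$\f g_2$&$\R^7\otimes\R^d$, $d\le2$&$\R^7$&$0$\\ \hline
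\end{tabular}
\end{table}

\begin{definition}\label{triple}
Let $\f k=\f k_0\oplus\dots\oplus\f k_r$, $r\ge0$, be a compact Lie algebra with orthogonal modules
$$\f v=\f v_0\oplus\dots\oplus\f v_r,\qquad \f z^*=\f w_0\oplus\dots\oplus\f w_r,$$
whose sum is faithful. For each $j\ge1$, assume that $(\f k_j,\f v_j,\f w_j)$ is a row of Table \ref{t2}, that the inclusion $\f w_j\subset\f{so}(\f v_j)$ is $\f k$-equivariant, and that $\f k_j$ acts trivially on the other summands. Let $\varphi:\f z^*\to\f k_0$ and $\psi_j:\f z^*\to\f e_j$ be $\f k$-equivariant linear maps with $\varphi(\zeta)\zeta=0$ for all $\zeta$. Put
$$J_\zeta=\varphi(\zeta)|_{\f v}+\sum_{j\ge1}\bigl(\zeta_j+\psi_j(\zeta)\bigr),$$
where $\zeta_j$ is the $\f w_j$-component of $\zeta$. We call $(\f k,\f v,\f z)$, together with these maps, a \emph{standard triple}.
\end{definition}

The map $J$ is equivariant, so $\f k$ acts on $\f n$ by derivations.

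\begin{remark}
The conditions on $\varphi$ make $\f z^*$ a compact Lie algebra with bracket $[\zeta,\eta]=\varphi(\zeta)\eta$, and $\varphi$ a homomorphism. For $r=0$ we get the naturally reductive nilmanifolds of \cite{G85}. Row 1 gives nilmanifolds of the centralizer type studied in \cite{N24}.
\end{remark}

\begin{lemma}\label{suff}
In a standard triple, for all $\zeta\in\f z^*$ and $X\in\f v$ there is $D\in\varphi(\zeta)+\bigoplus_{j\ge1}\f k_j$ with $D\zeta=0$ and $DX=J_\zeta X$.
\end{lemma}

\begin{proof}
Given $Z\in\f w_j$, $e\in\f e_j$ and $X\in\f v_j$, we must show that $(Z+e)X\in(\f k_j)_ZX$. In row 1 this is transitivity on spheres.

In rows 2--4, bring $Z$ to normal form. Then $Z+e$ preserves a splitting of $\f v_j$ into quaternionic lines, or into complex planes and at most one complex line. The stabilizer of $Z$ contains the product of the groups $Sp(1)$, $SU(2)$, $U(1)$ of these summands. This product is transitive on products of spheres.

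In rows 5 and 6 we may assume $Z\ne0$. Its stabilizer is $\f{su}(4)$ acting on $\R^8=\C^4$, or $\f{su}(3)$ acting on $\R^7=\C^3\oplus\R$. The operator $Z$ is a multiple of $i$ on the complex part and vanishes on $\R$. The complex parts of $d$ vectors lie in a complex hyperplane, and on a hyperplane $i$ agrees with a traceless skew-Hermitian operator.
\end{proof}

For the converse we fix the following setting.

\smallskip
\noindent$(*)$ $W\subset\f{so}(\f v)$ is a subspace with centralizer $\f c$ in $\f{so}(\f v)$. The algebra $\f k\supset\f c$ belongs to a compact subgroup of $SO(\f v)$ normalizing $W$. For all $J\in W$ and $X\in\f v$ there is $D\in\f k_J$ with $DX=JX$.
\smallskip

Let $\f f$ be the Lie algebra generated by $W$. By Lemma \ref{tan},
\begin{equation}\label{orb}
\f fX\subset\f kX\qquad(X\in\f v).
\end{equation}
The centre of $\f f$ lies in $\f c$. Since $\f k$ normalizes $\f f$, we have $\f k=\f c\oplus\f k'$ with $\f k'\subset[\f f,\f f]$. For a semisimple ideal $\f s$ of $\f f$, a subscript $\f s$ denotes projection from $[\f f,\f f]\oplus\f c$ to $\f s$. The subspace $W_{\f s}$ generates $\f s$ and is $\f k_{\f s}$-invariant. We use two observations repeatedly.

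\smallskip
\noindent(a) Let $U\subset\f v$ be an $\f s$-submodule, and let $T\in\f f+\f c$ annihilate $X\in U$. Then $T_{\f s}X=CX$ for some $C\in\f{so}(U)$ commuting with $\f s$: take the compression of $T_{\f s}-T$ to $U$. In particular, if $U$ is irreducible and $\F=\End_{\f s}U$, then $T_{\f s}$ preserves the line $\F X$.

\smallskip
\noindent(b) Let $\f s$ be simple and $U$ irreducible with $\dim_\F U>1$. Then $\f s$ acts effectively on the space of $\F$-lines. Hence no non-zero element of a given Cartan subalgebra preserves a generic line.
\smallskip

Call a simple ideal $\f s\subset\f f$ \emph{quaternionic} if it acts on $\f s\f v$ as $\Imm\Hq$ acts on $\Hq^n$, and the complementary ideal of $\f f$ annihilates $\f s\f v$. Call $\f s$ \emph{regular} if it is not quaternionic and either $W_{\f s}=\f s$ or $\f s\cong\f{sp}(1)$. Call it \emph{exceptional} otherwise.

\begin{lemma}\label{reg}
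For generic $J\in W$ there is $D\in\f k_J$ such that $D_{\f s}=J_{\f s}$ for all regular $\f s$.
\end{lemma}

\begin{proof}
Let $\f s$ be regular. For generic $J$, the centralizer $\f t$ of $J_{\f s}$ in $\f s$ is a Cartan subalgebra. Let $\f c'$ be the common centralizer of $\f s$ and $J$ in $\f{so}(\f v)$. Then $J-D\in\f t\oplus\f c'$ for all $D\in\f k_J$. It suffices to show that $(\f t\oplus\f c')_X\subset\f c'$ for generic $X$. A principal isotropy algebra is conjugate into every isotropy algebra, so it is enough to find one such $X$.

If $\f s\f v$ has an irreducible submodule with $\dim_\F U>1$, use (a) and (b). Otherwise $\f s=\Imm\Hq$ and $\f s\f v=\Hq^n$. As $\f s$ is not quaternionic, $J'=J-J_{\f s}$ is generically non-zero on $\f s\f v$. On an eigenspace of $J'^2$ in $\f s\f v$ with negative eigenvalue, $J'$ defines a complex structure commuting with $\f s\oplus\f c'$. This eigenspace contains a complex $\f s$-submodule $\C^2$. The arguments of (a) and (b) apply to its complex lines.
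\end{proof}

\begin{lemma}\label{exc}
Let $\f s$ be exceptional and let $U\subset\f s\f v$ be an irreducible $\f s$-submodule. Then $\f m=[\f k_{\f s},\f k_{\f s}]$ is simple, and for generic $J$ the projection of $\f k_J$ to $\f s$ is not abelian. Moreover, $W_{\f s}=\f w\oplus W_{\f s}^{\f m}$, where $(\f m,U,\f w)$ is $([\f k_j,\f k_j],\f v_j,\f w_j)$ for one of rows 2--6 with $d=1$, and $W_{\f s}^{\f m}\subset\f e_j$.
\end{lemma}

\begin{proof}
Since $W_{\f s}$ is a proper non-zero invariant subspace, $\f k_{\f s}\ne\f s$. Suppose that the projection of $\f k_J$ is abelian for generic $J$. Then it lies in a Cartan subalgebra together with $J_{\f s}$, and $(*)$, (a), (b) give $J_{\f s}\in\f k_{\f s}$. This is impossible, since $W_{\f s}$ generates $\f s$.

By \eqref{orb} and (a), $\f s$ is the sum of $\f k_{\f s}$ and the stabilizer of a generic line $\F X\subset U$. The stabilizer is proper, because $\f s$ has rank at least two. So it is a factor, and its simple ideal of rank at least two annihilates $X$. Apply Propositions \ref{oni} and \ref{pri}. The spin modules of $\f{so}(9)$ and $\f{so}(10)$ give no factor. We find that $\f k_{\f s}$ has a simple ideal $\f m$ with $(\f s,U;\f m)$ in the list
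\begin{equation}\label{list}
\begin{gathered}
(\f{su}(2n),\C^{2n};\f{sp}(n)),\quad(\f{so}(7),\R^7;\f g_2),\quad(\f{so}(7),\R^8;\f{su}(4)\text{ or }\f{sp}(2)),\\
(\f{so}(2n),\R^{2n};\f{su}(n),\ \f{sp}(\tfrac n2),\ \f{spin}(7)\text{ or }\f{spin}(9)),\quad n\ge3.
\end{gathered}
\end{equation}
Put $\E=\End_{\f m}U$. Then $\f k_{\f s}\subset\f m\oplus\Imm\E$ and $\f{so}(U)=\f m\oplus\Imm\E\oplus\f q$. For $\f m=\f{su}(n)$, $\f{sp}(n)$, $\f{spin}(7)$, $\f g_2$, $\f{spin}(9)$ respectively,
$$\f q=\Lambda^2\C^n,\quad \Herm_0\otimes\Imm\Hq,\quad\R^7,\quad\R^7,\quad\Lambda^3\R^9.$$
The three summands have no common constituent, so $W_{\f s}$ splits accordingly. Its part $\f w$ in $\f q$ is non-zero, since $W_{\f s}$ generates $\f s$. For $\f m=\f{spin}(9)$ the projection of a generic $\f k_J$ would vanish by Proposition \ref{pri}, so this case does not occur. The real module $\Lambda^2\C^n$ is irreducible, except that $\Lambda^2\C^4=\R^6\oplus\R^6$.

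For $\f m=\f{sp}(n)$ we have $\f w=\Herm_0\otimes P$ with $P\subset\Imm\Hq$. Suppose that $\dim P\ge2$, say $i,j\in P$. Then $\F=\R$. Choose $J$ with $J_{\f s}=A_1\otimes i+A_2\otimes j$, where $A_1,A_2$ are orthogonal, have different norms and do not commute. This tensor defines a symmetric form on $\Imm\Hq$ with three distinct eigenvalues. So an element of $\f k_{\f s}$ commuting with $J_{\f s}$ has no component in $\Imm\Hq$, and therefore commutes with $A_1$. By $(*)$ and (a), $(A_1X,J_{\f s}X)=0$ for all $X\in U$. This gives $[A_1,A_2]=0$, a contradiction. Hence we may assume $P=\R i$, and then $\f k_{\f s}\subset\f m\oplus\R i$.

In all cases, then, $\f k_{\f s}/\f m$ is abelian. If $W_{\f s}$ contained $\f m$, the projection of a generic $\f k_J$ would be abelian. Thus $W_{\f s}\subset\f w\oplus\Imm\E$.
\end{proof}

\begin{lemma}\label{sep}
In the notation of Lemma \ref{exc}, $\f s\f v=U\otimes\R^d$, where $d=1$ in rows 2--4, $d\le3$ in row 5, and $d\le2$ in row 6. The other exceptional ideals annihilate $\f s\f v$, and $\f m\subset\f s$ is an ideal of $\f k$.
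\end{lemma}

\begin{proof}
Let $U$ occur $d$ times in $\f v$, and let $t\le\min(d,4)$. Take $X=(x_1,2x_2,\dots,tx_t)\in U^t$ with $\F$-orthonormal $x_a$. The operator $\sum a^2x_ax_a^*$ on $U$ does not change when $X$ is moved by the centralizer of $\f s$ in $SO(U^t)$. By \eqref{orb} and (a), $\f s$ is the sum of $\f k_{\f s}$ and the common stabilizer of the lines $\F x_a$.

For $t=2$, the semisimple part of this stabilizer is $\f{su}(2n-2)\subset\f{su}(2n)$, $\f{su}(3)\subset\f{so}(7)$, or $\f{so}(n-2)\subset\f{so}(n)$. By Proposition \ref{oni} only rows 5 and 6 survive. The algebra $\f{so}(4)$ is not a factor, which gives the bounds on $d$. Consequently the centralizer of $\f s$ on each non-trivial isotypic component has rank at most one. So every other exceptional ideal annihilates $\f s\f v$.

Let $\widetilde{\f m}\subset\f k'$ be the simple ideal projecting onto $\f m$. Suppose that it projects non-trivially to an exceptional ideal $\f s_2$. Let $U_2\subset\f s_2\f v$ be irreducible, and suppose that either $\f s_2\ne\f s$ or $U_2\not\cong U$. By \eqref{list}, we may identify $U_2$ with $U$ as modules over $\widetilde{\f m}$, acting through its projections.

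The algebra $\f s+\f s_2$ is transitive on the product of the unit spheres of $U$ and $U_2$. This is clear if $\f s_2\ne\f s$. If $\f s_2=\f s$, then \eqref{list} leaves only two inequivalent $8$-dimensional modules of $\f{so}(8)$, where it holds by triality. By \eqref{orb} and (a), the algebra $\widetilde{\f m}\oplus\Imm\E\oplus\Imm\E$ is transitive on this product too. But it preserves the proper subset $\{(x,y):y\in\E x\}$, a contradiction. Hence $\f s\f v$ is isotypic, and $\widetilde{\f m}$ projects trivially to the other exceptional ideals.

The ideal $\widetilde{\f m}$ projects trivially to quaternionic ideals, by rank. Suppose that it projects non-trivially to a regular ideal. By Lemma \ref{reg} this projection is an isomorphism, so a generic $\f k_J$ has abelian projection to $\widetilde{\f m}$, and hence to $\f s$. This contradicts Lemma \ref{exc}. Thus $\widetilde{\f m}=\f m$.
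\end{proof}

\begin{prop}\label{blocks}
Assume $(*)$. Enlarge $\f k$ by the operators that equal $i$ on one of the spaces $\f s\f v$ belonging to row 4 and vanish on its complement. Then $(\f k,\f v,W^*)$ is a standard triple whose map $J$ is the inclusion of $W$. The added operators preserve every inner product on $W$ that was invariant before.
\end{prop}

\begin{proof}
For each quaternionic or exceptional ideal $\f s$ put $\f v_j=\f s\f v$. These spaces are mutually orthogonal. In the quaternionic case put $\f k_j=\f{sp}(n)\subset\f c$. In the exceptional case put $\f k_j=\f m$ and $\f w_j=[\f m,W]=\f w$. By Lemmas \ref{exc} and \ref{sep}, the $\f k_j$ are ideals of $\f k$ acting as in Definition \ref{triple}.

In row 4 we have $\f s=\f{so}(\f v_j)$, and both $\f k$ and $W^{\f m}$ act on $\f v_j$ through $\f u(2n+1)$. So the added operator commutes with them. It acts on the irreducible module $\f w_j$ by a multiple of its complex structure, which preserves all invariant inner products. We add it to $\f k_j$. Let $\f k_0$ consist of the elements that commute with all $\f k_j$ and vanish on the blocks of row 4.

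By Lemma \ref{reg}, $\f k$ projects onto the sum of the regular ideals. Let $\f k_{\rm reg}\subset\f k'$ be the ideal complementary to the kernel. It projects trivially to the exceptional ideals. For $J\in W$, let $\varphi(J)$ be the sum of the central component of $J$ in $\f f$ and of the element of $\f k_{\rm reg}$ with the same regular components as $J$. Then $\varphi:W\to\f k_0$ is linear and equivariant.

We check that $[\varphi(J),J]=0$. Only a quaternionic $\f s$ to which $\f k_{\rm reg}$ projects non-trivially needs attention. This projection is onto, so the complementary ideal of $\f k$ projects to zero. Hence for generic $J$ we have $\varphi(J)_{\f s}=D_{\f s}$ with $D$ from Lemma \ref{reg}, and $D_{\f s}$ commutes with $J_{\f s}$.

Finally, $J-\varphi(J)$ has only quaternionic and exceptional components. They lie in $\f w_j\oplus\f e_j$, and their $\f e_j$-parts define the maps $\psi_j$.
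\end{proof}

\begin{theorem}\label{nil}
A simply connected Riemannian nilmanifold is a GO-manifold if and only if its metric Lie algebra is the orthogonal sum $\f v\oplus\f z$ for a standard triple $(\f k,\f v,\f z)$, with a $\f k$-invariant inner product on $\f z$.
\end{theorem}

\begin{proof}
Lemma \ref{suff} shows that $D+X+Z$ fixes the covector dual to $X+Z\in\f v\oplus\f z$, where $\zeta$ is dual to $Z$. This proves sufficiency.

Conversely, by \cite{G96} the algebra $\f n$ is at most two-step nilpotent. Put $\f z=[\f n,\f n]$ and $\f v=\f z^\perp$, so that $J$ is injective. Let $\f k$ be the algebra of all skew-symmetric derivations. Gordon's criterion (\cite{G96}; see \cite[Proposition 7]{N17}) says that $J_\zeta X\in\f k_\zeta X$ for all $\zeta$ and $X$. Thus $(*)$ holds for $W=J(\f z^*)$, and Proposition \ref{blocks} applies.
\end{proof}

\section{On the nilradical and a reductive part}

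In this section $M=G/H$ is a simply connected GO-manifold and $G$ is its full connected isometry group. Let $\f n$ be the nilradical of $\f g$, let $\f z$ be the centre of $\f n$, and let $\f z_0$ be the centre of $\f g$. Since $\f n\cap\f h=0$, the metric induces an inner product on $\f n$. Let $\f o\subset\f g$ be the subalgebra of elements acting skew-symmetrically on $\f n$, and let $\widetilde{\f h}$ be the sum of $\f h$ and its centralizer in $\f g$.

By \cite[Lemma 8, Corollary 2, Propositions 5 and 6]{N17}, the algebra $\widetilde{\f h}$ is compactly embedded and lies in $\f o$, the radical lies in $\f n+\widetilde{\f h}$, and $[\f n,\f n]\subset\f z$. By \cite[proof of Proposition 3.1]{GN}, $\f g=\f o+\f n$.

\begin{lemma}
There is a reductive subalgebra $\f l$ with $\f h\subset\f l\subset\f o$, $\f g=\f l+\f n$ and $\f l\cap\f n=\f z_0$.
\end{lemma}

\begin{proof}
By \cite{Mo}, $\f o$ has an $\widetilde{\f h}$-invariant Levi factor. It is also a Levi factor of $\f g$. Let $\f l$ be its sum with $\widetilde{\f h}$, so that $\f g=\f l+\f n$. The Levi factor is an ideal of $\f l$. The complementary ideal lies in the radical of $\f g$ and is a quotient of the compact algebra $\widetilde{\f h}$, so it is abelian. An element of $\f l\cap\f n$ is therefore central in $\f l$. It acts on $\f n$ by a nilpotent skew-symmetric operator, so it lies in $\f z_0$. The reverse inclusion is clear.
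\end{proof}

Let $\f v$ be the orthogonal complement of $\f z$ in $\f n$, and let $\f z_1=[\f l,\f z]$. Then $\f z=\f z_0\oplus\f z_1$ and $\f g=\f l\oplus\f v\oplus\f z_1$. Write $\xi\in\f h^0$ as $(\lambda,X,Z)$, where $\lambda\in(\f l/\f h)^*$, $X\in\f v^*=\f v$ and $Z\in\f z_1^*$. Its restriction to $\f z$ is $\zeta=\lambda|_{\f z_0}+Z$. Accordingly we write $J_\zeta=J_\lambda+J_Z$.

\begin{lemma}\label{AB}
The cometric has the form
$$q=q_0(\lambda)+2\lambda(bZ)+|X|^2+q_1(Z),$$
where $b:\f z_1^*\to\f l/\f h$ is linear and $q_1$ is $\f l$-invariant. A form of this kind is central if and only if, for all $(\lambda,X,Z)$, each of the following systems has a solution $Y\in\f l$:
\begin{align}
&Y\equiv\tfrac12dq_0(\lambda),&&YZ=0,&&YX=J_\lambda X,&&\lambda([Y',Y])=0;\tag{A}\\
&Y\equiv bZ,&&YZ=0,&&YX=J_ZX,&&\lambda([Y',Y])=\lambda(b(Y'Z)).\tag{B}
\end{align}
Here the congruences are modulo $\f h$, and $Y'$ runs over $\f l$.
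\end{lemma}

\begin{proof}
Let $u\in\f g/\f h$ be orthogonal to $\f n$, and let $x$ be its $\f v$-component. For $u'\in\f z$, the covector dual to $u+u'$ vanishes on $\f v$. Its restriction $\zeta$ to $\f z$ is arbitrary. Lemma \ref{geo} gives $\zeta([x,\f v])=0$, so $x=0$. Hence $\f v$ is orthogonal to $(\f l+\f z_1)/\f h$, and $q$ has the stated form.

A representative of $\frac12dq(\xi)$ is $Y+X+b^*\lambda+\frac12dq_1(Z)$, with $Y\equiv\frac12dq_0(\lambda)+bZ$. Evaluate $\xi$ on its brackets with $\f z_1$, $\f v$ and $Y'\in\f l$. We find that it fixes $\xi$ exactly when
$$YZ=0,\qquad YX=J_\lambda X+J_ZX,\qquad\lambda([Y',Y])=\lambda(b(Y'Z))+\tfrac12dq_1(Z)(Y'Z).$$
Taking $\lambda=0$ shows that $q_1$ is invariant, so the last term vanishes. If $Y_\pm$ are solutions for $(\lambda,X,\pm Z)$, their half-sum solves (A) and their half-difference solves (B). Conversely, the sum of solutions of (A) and (B) is a solution for $\xi$.
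\end{proof}

Let $L\supset H$ be the connected subgroup with Lie algebra $\f l$, and give $B=L/H$ the cometric $q_0$. Define vector fields $\beta(Z)$ on $B$ by $\beta(Z)(aH)=a_*b(a^{-1}Z)$. The map $\beta$ is linear and $L$-equivariant.

Let $N$ be the simply connected group with Lie algebra $\f n$. The map $N\times B\to M$, $(n,aH)\mapsto naH$, is a submersion whose fibres are tangent to the antidiagonal action of $\f z_0$. Pull a covector of $M$ back to $N\times B$. Let $p$ be its component on $B$, and let $X$, $Z$ be the $\f v$- and $\f z_1$-parts of its left-trivialized component on $N$. By Lemma \ref{AB}, its squared length is
\begin{equation}\label{model}
q_0(p)+2p(\beta(Z))+|X|^2+q_1(Z).
\end{equation}

Let $\f d$ be the algebra of derivations $D$ of $\f n$ that annihilate $\f z_0$, preserve $\f v$, $\f z_1$, $|X|^2$ and $q_1$, and satisfy $\beta(DZ)=0$ for all $Z$. It is the Lie algebra of a compact group normalized by $L$.

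\begin{lemma}\label{split}
{\rm 1)} The algebra $\f d$ is realized as an ideal of $\f l$ contained in $\f h$.

{\rm 2)} Let $\f z_1^*=\f w\oplus\f w'$ be a $q_1$-orthogonal sum of submodules with $J(\f w)=0$. Suppose that $B$ is locally a Riemannian product $B_1\times B_2$, where $\beta(\f w)$ acts on $B_1$, while $\beta(\f w')$ and $\f z_0$ act on $B_2$. Then $B_1\times\f w^*$ is a local Riemannian factor of $M$.

{\rm 3)} If $M$ is de Rham irreducible, then $Z\mapsto(J_Z,\beta(Z))$ is injective.
\end{lemma}

\begin{proof}
1) Let $\f d$ act on the first factor of $N\times B$. It preserves \eqref{model} and the fibres, so it gives local Killing fields of $M$ vanishing at $o$. They extend to $M$, which is analytic and simply connected \cite{No}. Since $G$ is the full connected isometry group, they lie in $\f h$. They act on $\f n$ as $\f d$ and are normalized by $\f l$.

2) The group $N$ has the abelian direct factor $\f w^*$. The form \eqref{model} splits accordingly, and $\f z_0$ acts only on the complementary factor.

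3) Apply 2) to the kernel $\f w$, with $B_1$ a point. A non-zero submodule of $\f z_1^*$ has dimension at least two, so a non-zero kernel would make $M$ reducible.
\end{proof}

Let $\rho$ be the homomorphism from $\f l$ to the isometry algebra of $B$, and let $\f j$ be the Lie algebra generated by the fields $\beta(Z)$.

\begin{lemma}\label{kill}
The algebra $\f j$ is compact and semisimple. It consists of Killing fields whose lifts to $T^*B$ are tangent to the $L$-orbits. If $Y$ solves {\rm(B)}, then $\rho(Y)-\beta(Z)$ fixes the point $\lambda\in T_o^*B$.
\end{lemma}

\begin{proof}
At the point $a\lambda\in T^*B$, the Hamiltonians of $\beta(Z)$ and $\rho(Y)$ equal $\lambda(b(a^{-1}Z))$ and $\lambda(\Ad(a^{-1})Y)$. The first and last equations of (B) say that their differentials agree at $\lambda$. This proves the last assertion.

By equivariance and Lemma \ref{tan}, the lifts of all fields in $\f j$ are tangent to the $L$-orbits. So they preserve $q_0$ and the Hamiltonians of the central elements of $\f l$. Thus they are Killing fields commuting with the centre of $\f l$.

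The bounded Killing fields of $B$ form an ideal of its isometry algebra. This ideal is a compact Lie algebra, since the supremum norm on it is invariant. It contains $\beta(\f z_1^*)$ and $\rho(\f l_c)$, where $\f l_c$ is the sum of the compact simple ideals of $\f l$. Hence $\f j$ is an ideal of the compact algebra $\f j+\rho(\f l_c)$. Non-compact simple ideals of $\f l$ act trivially on the orthogonal module $\f z_1^*=\f l\f z_1^*$. Therefore $\beta(\f z_1^*)=[\rho(\f l_c),\beta(\f z_1^*)]\subset[\f j,\f j]$, and $\f j$ is semisimple.
\end{proof}

Thus $\f j$ is a direct summand of $\widehat{\f g}=\rho(\f l)+\f j$. Let $\pi:\f l\to\f j$ be $\rho$ followed by the projection. Denote by $\mathcal E$ the homogeneous space $(Spin(7)\ltimes\R^7)/G_2$, which is diffeomorphic to $S^7\times\R^7$.

\begin{prop}\label{dich}
Let $M$ be de Rham irreducible. Then either $M$ is isometric to $\mathcal E$ with an invariant metric, or for generic $(\lambda,Z)$ every solution of {\rm(B)} satisfies $\pi(Y)=\beta(Z)$.
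\end{prop}

\begin{proof}
Let $\f s$ be a simple ideal of $\f j$, and let $\widehat{\f h}$ be the isotropy algebra of $\widehat{\f g}$ at $o$. Let $\f a$, $\f b$, $W$ and $S$ be the projections to $\f s$ of $\widehat{\f h}$, $\rho(\f l)$, $\beta(\f z_1^*)$ and $\beta(Z)$. Identify $\f s^*$ with $\f s$. As $\lambda$ varies in $T^*_oB$, the element $\mu=\lambda|_{\f s}$ runs over $(\widehat{\f h}\cap\f s)^\perp$. System (A) gives $\f l=\f h+\f l_Z$. Together with Lemma \ref{kill}, this yields
\begin{equation}\label{two}
\f s=\f a+\f s_S,\qquad\f s=\f b+\f a_\mu.
\end{equation}
Also, $\widehat{\f h}\cap\f s$ is an ideal of $\f a$. It differs from $\f s$, since $\f s$ acts effectively on $B$.

\emph{Case 1: $\f a=\f s$.} Then $\widehat{\f h}\cap\f s=0$, so $\f a_\mu$ is generically abelian. Proposition \ref{oni} gives $\f b=\f s$, and hence $W=\f s$. For a solution of (B), the $\f s$-component of $\rho(Y)-\beta(Z)$ commutes with both $S$ and $\mu$. So it vanishes for generic $(\lambda,Z)$. If all simple ideals of $\f j$ fall under this case, we are done.

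\emph{Case 2: $\f a\ne\f s$.} For $S\ne0$ the factor $\f s_S$ has a non-zero centre. By Proposition \ref{oni}, $(\f s,\f a)$ is $(\f{su}(2n),\f{sp}(n))$, $(\f{so}(7),\f g_2)$ or $(\f{so}(2n),\f{so}(2n-1))$. Since $\f s_S$ is never abelian, $W\ne\f s$, and so $\f b\ne\f s$.

For generic $\mu\perp\f a$, the algebra $\f a_\mu$ is $\f{sp}(1)^n$, $\f{su}(3)$ or $\f{so}(2n-2)$, respectively. It must be a factor by \eqref{two}. This forces $\f s=\f{so}(8)$, $\f a=\f{so}(7)$, $\f b=\f{spin}(7)$ and $W=\R^7$. Moreover $\f a\subset\widehat{\f h}$, since otherwise $\widehat{\f h}\cap\f s=0$ and $\mu$ could be taken regular. Hence $B$ is locally a Riemannian product $S^7\times B_2$, with $\f s$ acting on $S^7$ and the complementary ideal on $B_2$.

Let $\f m\cong\f{spin}(7)$ be the simple ideal of $\f l$ projecting onto $\f b$. The complementary ideal, which contains $\f z_0$, acts trivially on $S^7$. Apply (A) with $\lambda\in T_o^*S^7$, so that $J_\lambda=0$. It shows that the projection of $\f l_{(X,Z)}$ to $\f m$ is transitive on $S^7$ for all $X$ and $Z$.

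Let $U$ be a non-trivial irreducible $\f m$-submodule of $\f v\oplus\f z_1^*$. All irreducible $\f m$-modules are of real type. So the compression argument (a) shows that $\f m_u$ is transitive on $S^7$ for every $u\in U$. By Propositions \ref{oni} and \ref{pri}, $U$ is $\R^7$ or $\R^8$. The latter is impossible, since $G_2$ has fixed points on $S^7$.

Put $\f w=\f m\f z_1^*$, a sum of copies of $\R^7$. By (B), each $J_Z$ preserves the $\f l$-submodules $\f v^{\f m}$ and $\f m\f v=\R^7\otimes\R^d$. Their exterior squares do not contain $\R^7$. Hence $J(\f w)=0$.

Next, $\f m$ projects trivially to every other simple ideal of $\f j$. For an ideal of Case 1, a non-trivial projection would put the adjoint module of $\f m$ into $\f z_1^*$. For an ideal of Case 2, it would make $Spin(7)$ transitive on $S^7\times S^7$, whereas this action preserves the inner product.

So $\beta(\f w)\subset\f s$, while $\beta((\f z_1^*)^{\f m})$ has no $\f s$-component because $W^{\f m}=0$. By Lemma \ref{split}, $\f w=\R^7$ and $M$ is locally $S^7\times\R^7$ with the cometric \eqref{model}. This cometric is invariant under $Spin(7)\ltimes\R^7$. Both manifolds are complete, analytic and simply connected, so they are isometric.
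\end{proof}

\section{The classification}

\begin{definition}\label{std}
Let $(\f k,\f v,\f z)$ be a standard triple, and let $\f p$ be a reductive Lie algebra whose centre contains a copy of $\f z^{\f k}$. Let $\f g$ be the quotient of $\f p\oplus(\f k\ltimes\f n)$ in which the two copies of $\f z^{\f k}$ are identified. Let $\f h\subset\f p\oplus\f k$ be a subalgebra containing $\f k_1,\dots,\f k_r$. A Riemannian homogeneous space $G/H$ with these Lie algebras is \emph{standard} if its cometric is
\begin{equation}\label{form}
q(\xi)=q_0(\xi|_{\f p})+\bigl|\xi|_{\f v}\bigr|^2+q_1(\zeta)+2\xi(\varphi(\zeta)),\qquad\zeta=\xi|_{\f z},
\end{equation}
where $q_1$ is a $\f k$-invariant quadratic form on $\f z^*$, and $q_0$ is a central quadratic form for $(\f p,\f p\cap\f h)$.
\end{definition}

The possible forms $q_0$ are the combinations listed in Theorem \ref{red}. Thus standard spaces are built from Tables \ref{t1} and \ref{t2}. The only further condition on \eqref{form} is that it be positive definite on $\f h^0$.

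\begin{remark}
For $\f n=0$ we recover the spaces of Theorem \ref{red}. For $\f p=\f z^{\f k}$ and $\f h=\f k$ we recover those of Theorem \ref{nil}. The last term of \eqref{form} is the kind of coupling that occurs in Storm's construction of naturally reductive spaces \cite{St}.
\end{remark}

\begin{theorem}\label{main}
A simply connected Riemannian manifold is a GO-manifold if and only if it is isometric to the product of a standard space and of finitely many copies, possibly none, of $\mathcal E=(Spin(7)\ltimes\R^7)/G_2$ with arbitrary invariant metrics.
\end{theorem}

\begin{proof}
\emph{Standard spaces are GO-spaces.} Let $\xi\in\f h^0$ and $X=\xi|_{\f v}$. Choose $Y\in\f p$ that represents $\frac12dq_0$ and fixes $\xi|_{\f p}$. Choose $D$ as in Lemma \ref{suff}, and define $u\in\f z$ by $\eta(u)=\xi(\varphi(\eta))$ for $\eta\in\f z^*$. Since $D\equiv\varphi(\zeta)$ modulo $\f h$, the element
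$$E=Y+D+X+u+\tfrac12dq_1(\zeta)$$
represents $\frac12dq(\xi)$.

The form $\xi([E,\cdot\,])$ vanishes on $\f p$ by the choice of $Y$, and on $\f z$ and $\f v$ by the choice of $D$. Let $Y'\in\f k$. The forms $|X|^2$ and $q_1$ are invariant, and $\xi$ vanishes on the ideals $\f k_j$, $j\ge1$. Therefore
$$\xi([E,Y'])=\xi([\varphi(\zeta),Y'])+\zeta([u,Y'])=-\xi(\varphi(Y'\zeta))+(Y'\zeta)(u)=0.$$
Hence $q$ is central.

\emph{$\mathcal E$ is a GO-space.} Use the criterion of Lemma \ref{AB} with $\f l=\f{spin}(7)$, $\f v=0$ and $\f z_1=\R^7$. For any invariant metric, $q_0$ is round, $q_1$ is invariant, and $\beta(Z)$ is a multiple of Clifford multiplication by $Z$ on $S^7$. For $Z\ne0$ we have $\f l_Z=\f{su}(4)$, and $\beta(Z)$ is a multiple of $i$ on $\R^8=\C^4$.

A point of $S^7$ and a tangent vector at it lie in a complex plane. The great circles in that plane are orbits of one-parameter subgroups of $SU(2)$, which solves (A). On that plane $i$ agrees with an element of $\f{su}(4)$, which solves (B). The case $Z=0$ follows at once.

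\emph{Necessity.} A product of simply connected manifolds is a GO-manifold exactly when its factors are, and products of standard spaces are standard. So we may assume that $M$ is de Rham irreducible and not isometric to $\mathcal E$. We use the notation of Section 4.

\emph{Step 1: the structure of $\f l$.} By Proposition \ref{dich}, $\pi$ is onto. Since $\beta(YZ)=[\pi(Y),\beta(Z)]$, the image of $\beta$ is an ideal of $\f j$, and so equals $\f j$. Let $\f u$ be the semisimple ideal of $\f l$ complementary to $\ker\pi$. Put
$$\sigma=(\pi|_{\f u})^{-1}\beta:\f z_1^*\to\f u.$$
This map is equivariant and onto. For generic $(\lambda,Z)$, a solution of (B) has $\f u$-component $\sigma(Z)$.

The last equation of (B), with $Y'\in\f u$, now gives $b(Y'Z)\equiv\sigma(Y'Z)$ modulo $\f h$. On the $\f u$-fixed vectors $\beta$ vanishes, and hence so do $b$ and $\sigma$. Thus $b\equiv\sigma$.

Let $\f p$ be the kernel of the action of $\f l$ on $\f n$. The ideal $\ker\pi$ contains $\f p$ and $\f d$, and it acts on $\f n$ through $\f d$. By Lemma \ref{split},
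$$\f l=\f p\oplus\f k,\qquad\f k=\f u\oplus\f d,\qquad\f d\subset\f h,\qquad\f p\cap\f n=\f z_0=\f z^{\f k}.$$

\emph{Step 2: the form $q_0$.} For generic $Z$, the algebra $\f l_Z$ projects into a Cartan subalgebra of $\f u$. As $\f l=\f h+\f l_Z$, this Cartan subalgebra and the projection of $\f h$ span $\f u$. A homogeneous space of a compact semisimple group has finite fundamental group, so a torus is transitive on it only if it is a point. Hence $\f h$ projects onto $\f u$, and $\f l=\f h+\f p$.

It follows that $\f h\cap\f u$ is an ideal of $\f l$ acting trivially on $B$, so it is zero. Thus $\lambda|_{\f u}$ is arbitrary. The $\f u$-component of a solution of (A) fixes both $\sigma(Z)$ and $\lambda|_{\f u}$, so generically it vanishes. The $\f p$-component then represents $\frac12dq_0(\lambda)$ and fixes $\lambda|_{\f p}$. So $q_0$, regarded as a form in $\lambda|_{\f p}$, is central for $(\f p,\f p\cap\f h)$.

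\emph{Step 3: the nilradical.} Add the $\f k$-components of solutions of (A) and (B). For a dense set of $\zeta$ and all $X$, this gives $D\in\f k_\zeta$ with $DX=J_\zeta X$ and with $\f u$-component $\sigma(Z)$.

To make use of the last condition we enlarge $\f v$. For each simple ideal of $\f u$, choose an absolutely irreducible real module of dimension greater than $\max(8,\dim\f v)$. Let $V$ be the sum of these modules, with $\f d$ acting trivially. Put
$$\f v^+=\f v\oplus V,\qquad J^+_\zeta=J_\zeta\oplus\sigma(Z)|_V,\qquad W=J^+(\f z^*).$$
By Lemma \ref{split}, $J^+$ is injective on $\f z_1^*$. So its kernel lies in the trivial module $\f z_0^*$, and $\f k$ acts faithfully on $\f v^+$. By the choice of $V$, the centralizer of $W$ in $\f{so}(\f v^+)$ annihilates $V$, so it lies in $\f d$. By Lemma \ref{tan}, condition $(*)$ holds for $(W,\f k)$.

Apply Proposition \ref{blocks}. No summand of $V$ is a constituent of a block, by the choice of its type and dimension. Hence $V\subset\f v_0$. Consequently the $\f u$-component of $\varphi(J^+_\zeta)$ is $\sigma(Z)$, the algebras $\f k_j$ with $j\ge1$ annihilate $V$, and $\sigma(\f w_j)=0$. So these $\f k_j$, including the operators added in row 4, lie in $\f d\subset\f h$.

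Compose $\varphi$ and the $\psi_j$ with $J^+$, and discard $V$. The relation $\varphi(\zeta)\zeta=0$ holds in $\f z^*$, because its left side lies in $\f z_1^*\cap\ker J^+$. Thus $(\f k,\f v,\f z)$ is a standard triple with Lie algebra $\f n$. Finally $\varphi(\zeta)\equiv\sigma(Z)\equiv bZ$ modulo $\f h$, so the cometric of Lemma \ref{AB} has the form \eqref{form}.
\end{proof}

\section{Conclusion}

Theorem \ref{main} produces every simply connected GO-manifold, but different data may produce the same manifold. For example, the $15$-dimensional group of Heisenberg type arises from each of rows 2, 3 and 5 of Table \ref{t2}.

\begin{quest}
Which standard spaces are isometric, and what are their full isometry groups?
\end{quest}

For reductive groups, Theorem \ref{red} treats every presentation $G/H$. For other groups, our proof uses the fact that $G$ is the full connected isometry group.

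\begin{quest}
Given a standard space, for which non-reductive transitive groups is it a GO-space?
\end{quest}

\end{document}
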